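\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Pinching cones for nonnegative isotropic curvature in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in all sufficiently large dimensions, every complete ancient Ricci flow with nonnegative isotropic curvature has nonnegative complex sectional curvature. This removes the hypothesis of uniformly positive isotropic curvature from the curvature improvement that underlies the classification theorems of Cho--Li, Cho and Brendle--Tsiamis. No noncollapsing or curvature bound is assumed. The result follows from a pinching estimate of Hamilton--Ivey type whose constants do not depend on the initial metric. The proof uses two coupled families of cones, each containing every curvature tensor with nonnegative complex sectional curvature. Low dimensions are not treated.
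\end{abstract}

\section{Introduction}

Extend an algebraic curvature tensor $R$ on $\mathbb R^n$, and the inner product $\ip{\cdot}{\cdot}$, complex multilinearly. Put $R[X\wedge Y]=R(X,Y,\bar X,\bar Y)$. The tensor is \emph{weakly PIC} if $R[X\wedge Y]\ge0$ whenever $\ip XX=\ip XY=\ip YY=0$, and \emph{PIC} if this inequality is strict for $X\wedge Y\ne0$. It is \emph{weakly PIC$_2$} if $R[X\wedge Y]\ge0$ for all $X,Y\in\mathbb C^n$. The intermediate condition PIC$_1$ means that the product with a line is PIC. A flow is \emph{uniformly PIC} if $\Scal>0$ and $R-\theta\,\Scal\,I$ is weakly PIC for a fixed $\theta>0$, where $I=\frac12\id\wedge\id$. Isotropic curvature goes back to Micallef--Moore \cite{MM}. Its preservation by the Ricci flow is due to Hamilton \cite{Ham} for $n=4$, and to Brendle--Schoen \cite{BS} and Nguyen \cite{Ng} in general.

Using pinching cones in the spirit of B\"ohm--Wilking \cite{BW}, Brendle \cite{Br19} showed for $n\ge12$ that a compact PIC flow is almost weakly PIC$_2$ where its curvature is large. Chen \cite{Chen} reached $n\ge9$, Cho \cite{Cho} reached $n=8$, and Brendle--Tsiamis \cite{BT} treated all $n\ge5$. By the arguments of Cho--Li \cite{CL}, these cones show that a complete ancient uniformly PIC flow is weakly PIC$_2$. If it is also noncompact and $\kappa$-noncollapsed, it is a quotient of the round cylinder or the Bryant soliton \cite{BN,CL,Cho,BT}.

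All these cones lie in the interior of the PIC cone, apart from the origin, so the method needs uniformity. Less is known without it. Ancient weakly PIC$_1$ flows are weakly PIC$_2$ \cite{BCRW,LN}, and ancient weakly PIC flows have two-nonnegative Ricci curvature \cite{LN}. Xu \cite{Xu} proved that PIC shrinking solitons are uniformly PIC. Cao--Xie \cite{CX} proved that four-dimensional complete ancient weakly PIC flows have nonnegative curvature operator, using the splitting of $\Lambda^2\mathbb R^4$. We remove uniformity in all high dimensions.

\begin{theorem}\label{thm:main1}
There is an absolute constant $n_0$ such that, for $n\ge n_0$, every complete ancient weakly PIC Ricci flow $(M^n,g(t))$ is weakly PIC$_2$. Moreover:
\begin{enumerate}
\item If $M$ is noncompact and $g(t)$ is PIC, then the universal cover of $(M,g(t))$ is diffeomorphic to $\mathbb R^n$, or isometric to $\Sigma\times\mathbb R$ with $\Sigma$ diffeomorphic to $S^{n-1}$.
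\item If the flow is $\kappa$-noncollapsed and of Type I, then it is locally symmetric.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main2}
Let $n\ge n_0$ and $\delta>0$. There is $C=C(n,\delta)$ such that, on every complete weakly PIC Ricci flow $(M^n,g(t))$, $t\in[0,T]$, the tensor $R+(\delta\,\Scal+C/t)\,I$ is weakly PIC$_2$ for $t>0$.
\end{theorem}

In particular, complete weakly PIC gradient steady solitons of dimension $n\ge n_0$ have nonnegative sectional curvature. The first alternative in (1) cannot be narrowed to the Bryant soliton, because of Lai's examples \cite{Lai}. One expects both theorems to hold for all $n\ge5$, but we do not prove this. The constant $n_0$ is effective, but we have not computed it, and we make no claim in dimension eight.

\paragraph{Outline of the pinching-cone construction.}
There are three ingredients.
\begin{enumerate}
\item[(a)] The first family bounds the failure of PIC$_1$ by $\e\,\Ric$ and a scalar term of order $\e^3$. These terms come from the second families of \cite{Br19} and \cite{BT}. There a B\"ohm--Wilking transformation cancels a quadratic error in the Ricci tensor, at the price of strict PIC. We recover this error from the second variation instead, by mixing each variation with its complex conjugate. This refines the arguments of \cite{BS,Ng,Wi}.
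\item[(b)] The mixing creates a cross term of unknown sign. We cancel it by adding a partial trace of the curvature to the defining inequality. The cancellation determines the coefficient of this trace, which is the square root in \eqref{eq:F}.
\item[(c)] The calculation needs lower bounds for complex sectional curvatures. These come from a second family, which is a quantitative form of the passage from PIC$_1$ to PIC$_2$ in \cite{BCRW,LN}.
\end{enumerate}
Weakly PIC lets us start at $\e\approx1/n$. For large $n$ the whole argument therefore takes place at small $\e$.

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:overview} defines the cones, states the two invariance theorems and derives the main results. Sections \ref{sec:first} and \ref{sec:second} prove the invariance theorems.

\paragraph{AI disclosure.}
This paper was written by an AI system. The computations have not been checked by computer algebra.

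\section{Preliminaries}\label{sec:prelim}

In an evolving frame, $(\partial_t-\Delta)R=Q(R)$, where
\begin{equation}\label{eq:Q}
\begin{split}
\tfrac12Q(R)[X\wedge Y]={}&\tfrac12\sum|R(X,Y,e_i,e_j)|^2+\sum R(X,e_i,\bar X,e_j)R(Y,e_i,\bar Y,e_j)\\
&-\sum R(X,e_i,\bar Y,e_j)R(Y,e_i,\bar X,e_j).
\end{split}
\end{equation}
We have $\Ric(Q(R))=2R*\Ric$ and $\Scal(Q(R))=2|\Ric|^2$, where $(R*H)_{ik}=\sum R_{ijkl}H_{jl}$.

We write $(\cdot,\cdot)$ and $|\cdot|$ for Hermitian products and norms of tensors. For bilinear forms, put $B[a]=B(a,\bar a)$ and, in a real orthonormal basis,
\[
B\cdot B'=\sum B_{ij}B'_{ij},\qquad \{B,B'\}=\sum B_{ij}\overline{B'_{ji}},\qquad \{B\}=\{B,B\}=|B|^2-\tfrac12|B-B^T|^2 .
\]
If $B$ is skew and $|a|=1$, then $|B(a,\cdot)|^2\le\frac12|B|^2$.

\subsection{Elementary consequences of weakly PIC}

A \emph{test pair} consists of a null vector $\zeta$ with $|\zeta|=1$ and a vector $\eta\in E:=\{\zeta,\bar\zeta\}^\perp$ with $\ip\eta\eta=1$. In a suitable real orthonormal basis,
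\[
\zeta=(e_1+ie_2)/\sqrt2,\qquad \eta=\eta_\vartheta:=\cosh\vartheta\,e_3+i\sinh\vartheta\,e_4 .
\]
Let $W=\{w\in E:\ip w\eta=0\}$. It is the Hermitian complement of $\bar\eta$ in $E$. Define $A(a,b)=R(\zeta,a,\bar\zeta,b)$ on $E$, and put
\[
k=R_{1212},\quad \tau=\tr A,\quad \rho=\Ric[\zeta]=k+\tau,\quad f=-A[\eta],\quad y=\tr_WA=\tau-\frac{A[\bar\eta]}{|\eta|^2}.
\]

\begin{lemma}\label{lem:wpic}
Let $n\ge6$ and let $R$ be weakly PIC. Then:
\begin{enumerate}
\item $|R|\le C(n)\,\Scal$, $\Ric\le\frac12\Scal$, and $(n^2-7n+14)k+2(n-5)\rho+\Scal\ge0$;
\item $A[w]\ge f\,|\ip ww|$ for $w\in W$;
\item $y\ge0$, and if $f\ge0$ then $\min\{y,\tau\}\ge(n-4)f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \cite[Lemma 2.2]{Cho}. The form $A$ is nonnegative on null vectors, and averaging over $w\pm i\ip ww^{1/2}\eta$ gives (2). Let $w_0=\partial_\vartheta\eta_\vartheta$. Then $y=A[w_0]/|\eta|^2+\sum_{j\ge5}A[e_j]$. Any two of the numbers $A[w_0],A[e_5],\dots,A[e_n]$ have nonnegative sum, and each is at least $f$. Together with $A[e_3]+A[e_4]\ge0$, this gives (3).
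\end{proof}

The first assertion of the next lemma is the usual trace inequality behind the preservation of PIC \cite{BS,Wi}.

\begin{lemma}\label{lem:trace}
Let $M(p,q)=M_1[p]+2\re D(q,\bar p)+M_2[q]$ be a nonnegative Hermitian form on $\mathbb C^m\oplus\mathbb C^m$. Then $|\{D\}|\le M_1\cdot M_2$. Suppose also that
\[
M(p,q)\ge|a_2\ip pp+a_1\ip qq+2\Omega(p,q)|
\]
with $a_1,a_2\ge0$ and $\Omega$ skew. Then $M_1\cdot M_2-\{D\}\ge m\,a_1a_2$.
\end{lemma}

\begin{proof}
By approximation, assume $M=|P_1p+P_2q|^2$ with $P=(P_1,P_2)$ invertible. Then $M_1\cdot M_2\pm\{D\}=\frac12|P_1P_2^T\pm P_2P_1^T|^2$. Under the second hypothesis, the symmetric matrix of the quadratic form on the right is $N=P^TN_0P$, where $N_0$ has operator norm at most $1$. Let $J$ be the standard symplectic matrix. Then $JN$ is similar to $PJP^TN_0$. Its eigenvalues are $\nu\pm i\sqrt{a_1a_2}$, where $\nu$ runs over the eigenvalues of $\Omega$. Schur's inequality gives $|PJP^T|^2\ge2m\,a_1a_2$.
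\end{proof}

\subsection{The maximum principle}

The following localization is due to B.-L.~Chen \cite{BLC}; compare \cite[Corollary 2.4]{CL}.

\begin{lemma}\label{lem:chen}
Let $w\ge0$ be continuous on a complete Ricci flow defined on $[0,T]$. Suppose that $(\partial_t-\Delta)w\le-cw^2$ in the barrier sense wherever $tw>B$, with $c>0$ and $B\ge0$. Then $tw\le\max\{B,1/c\}$.
\end{lemma}

\begin{proof}
Fix $x_0$ and choose $r$ with $\Ric\le(n-1)r^{-2}$ on $B_t(x_0,r)$ for all $t$. By \cite[Lemma 8.3]{Pe}, $d=d_t(x_0,\cdot)+2(n-1)t/r$ is a supersolution of the heat equation outside these balls. Let $\chi=\varphi(d/a)$ with $a$ large. Here $\varphi$ is a nonincreasing cutoff, equal to $1$ on $[0,1]$, with $2\varphi'^2/\varphi-\varphi''\le C$. At a maximum of $t\chi w$ exceeding $B$ we have $0\le\chi w-ct\chi w^2+Ca^{-2}tw$. Hence $t\chi w\le(1+CTa^{-2})/c$ there. Let $a\to\infty$.
\end{proof}

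Fix $n$. Let $\cL$ be the set of all limits of $R/\Scal$, in orthonormal frames, at points $(x_j,t_j)$ of complete weakly PIC flows $(M_j^n,g_j(t))_{t\in[0,T_j]}$ with $t_j\Scal(x_j,t_j)\to\infty$. It is a compact $O(n)$-invariant set of weakly PIC tensors.

\begin{lemma}\label{lem:mp}
\begin{enumerate}
\item Every $R\in\cL$ satisfies $\rho\ge0$ for all $\zeta$.
\item Let $\mathcal F$ be a compact $O(n)$-invariant set of linear functionals. Suppose that $\ell(Q(R))>0$ whenever $R\in\cL$, $\ell\in\mathcal F$ and $\ell(R)=\min_{\ell'\in\mathcal F}\ell'(R)\le0$. Then every $\ell\in\mathcal F$ is nonnegative on $\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We follow \cite{Br19,LN}. At a minimizing $\zeta$ with $\rho<0$, in an eigenbasis of $\Ric$,
\[
(R*\Ric)[\zeta]=\rho^2+\sum_{j\ge3}A[e_j](\Ric_{jj}-\rho).
\]
The weights $\Ric_{jj}-\rho$ are nonnegative. Since $\Ric\le\frac12\Scal$, none exceeds the sum of the others. As $A[e_i]+A[e_j]\ge0$ for $i\ne j$, the sum is nonnegative. Lemma \ref{lem:chen} gives $\rho\ge-1/(2t)$ on every flow.

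(2) By compactness there are $B,c>0$ with the following property on every flow: if $t\,\Scal\ge B$ and $\ell$ is minimizing with $\ell(R)\le0$, then $\ell(Q(R))\ge c\,\Scal^2$. The function $w=\max\{0,-\min\ell(R)\}$ is at most $C\,\Scal$. So Lemma \ref{lem:chen} bounds $tw$ independently of the flow, and $w=0$ on $\cL$.
\end{proof}

\section{Overview of the proof}\label{sec:overview}

From now on $n$ is sufficiently large and $0<\e\le\e_0:=11/(10n)$.

\subsection{The first family of pinching cones}

\begin{definition}
For a test pair, put
\begin{equation}\label{eq:F}
F_\e(R;\zeta,\eta)=A[\eta]+\e\bigl(\sqrt{1+2\e|\eta|^2}-1\bigr)y+\e\rho+\tfrac{12}5\e^3\Scal .
\end{equation}
Let $\cC(\e)$ be the cone of weakly PIC tensors with $\rho\ge0$ and $F_\e\ge0$ for all test pairs.
\end{definition}

Suppose that $R\ne0$ is weakly PIC, $\rho\ge0$ and $F_\e\le0$. Then $f>0$, and Lemma \ref{lem:wpic}(3) gives
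\begin{equation}\label{eq:compact}
\e\bigl(\sqrt{1+2\e|\eta|^2}-1\bigr)\le1/(n-4).
\end{equation}
So only a compact set of test pairs matters.

\subsection{The second family of pinching cones}

\begin{definition}
Put $G=\frac32\e\,\Ric+9\e^3\Scal\,\id$ and $c_0=\frac{23}{10}\e^2\Scal$. Let $\tilde\cC(\e)$ be the cone of tensors satisfying
\[
\tilde F_\e(R;\eta_1,\eta_2):=R[\eta_1\wedge\eta_2]+G[\eta_1]+G[\eta_2]+c_0\ge0
\]
for all $\eta_1,\eta_2\in\mathbb C^n$ with $\ip{\eta_i}{\eta_j}=\delta_{ij}$.
\end{definition}

Taking $\eta_1,\eta_2$ real shows that every tensor in $\cC(\e')\cap\tilde\cC(\e')$, with $\e'\le2\e$, satisfies
\begin{equation}\label{eq:k}
k\ge-10(\e\rho+\e^2\Scal)\quad\text{for all }\zeta .
\end{equation}

\begin{theorem}\label{thm:first}
Let $0\ne R\in\cC(\e)\cap\tilde\cC(\e)$. If $F_\e(R;\zeta,\eta)=0$, then $F_\e(Q(R);\zeta,\eta)>0$.
\end{theorem}

\begin{theorem}\label{thm:second}
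Let $0\ne R\in\cC(\e)$ satisfy \eqref{eq:k}. Then $\tilde F_\e(R;\cdot,\cdot)>0$ outside a compact set depending only on $n$ and $\e$. If it has a nonpositive minimum at $(\eta_1,\eta_2)$, then $\tilde F_\e(Q(R);\eta_1,\eta_2)>0$.
\end{theorem}

\subsection{Linking the two families}

\begin{lemma}\label{lem:link}
Let $R\in\cC(\e)$ satisfy \eqref{eq:k}. Then:
\begin{enumerate}
\item $-A[\eta]\le\frac32\e\rho+8\e^3\Scal$ for all test pairs;
\item $\Ric\ge-1.51\,\e\,\Scal$, and $G[\eta]\ge-2.27\,\e^2\Scal$ whenever $\ip\eta\eta=1$;
\item if also $R\in\tilde\cC(\e)$, then $S=R+G\wedge\id+c_0I$ is weakly PIC$_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $\zeta$ and let $f_*=\sup_\eta(-A[\eta])$. It is finite by Lemma \ref{lem:wpic}, and we may assume it is positive. For fixed $e_3,e_4$ we have $A[\eta_\vartheta]=pe^{2\vartheta}+qe^{-2\vartheta}+\mathrm{const}$ with $p,q\ge0$. After reflecting $e_4$, it suffices to treat $q\ge p$ and $\vartheta\ge0$. Then
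\[
y\le\tau+f_*-2(q-p)\tanh2\vartheta .
\]
Define $\vartheta_1>0$ by $\e\cosh2\vartheta_1=\frac35$, and note that $0.483<\sqrt{11/5}-1<0.49$. For $\vartheta\le\vartheta_1$, the inequality $F_\e\ge0$ gives
\[
-A[\eta_\vartheta]\le\e\rho+\tfrac{12}5\e^3\Scal+0.49\,\e(\tau+f_*).
\]
At $\vartheta_1$ we may subtract $0.96\,\e(q-p)$ from the right side. For $\vartheta\ge\vartheta_1$,
\[
A[\eta_{\vartheta_1}]-A[\eta_\vartheta]\le(q-p)e^{-2\vartheta_1}\le0.84\,\e(q-p).
\]
So the bound holds for all $\vartheta$. Take the supremum, and use $\tau=\rho-k$ and \eqref{eq:k}.

(2) By (1), $R_{1313}+R_{2323}\ge-G_{11}-G_{22}$ in every frame. Summing gives $\Ric_{33}\ge G_{33}-\tr G$, which implies the first bound. Since $G$ is two-nonnegative, $G[\eta_\vartheta]\ge G_{33}$. This implies the second.

(3) Multiples of bivectors $\eta_1\wedge\eta_2$, with $\ip{\eta_i}{\eta_i}=1$ and the $\eta_i$ in the complexifications of orthogonal real planes, are dense among decomposable bivectors. For these, with $\kappa_i=|\eta_i|^2\ge1$,
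\[
S[\eta_1\wedge\eta_2]-\tilde F_\e=(G[\eta_1]+c_0)(\kappa_2-1)+(G[\eta_2]+c_0)(\kappa_1-1)+c_0(\kappa_1-1)(\kappa_2-1)\ge0.\qedhere
\]
\end{proof}

\paragraph{Derivation of Theorem \ref{thm:main2} (pinching estimate).}
Call $\e$ \emph{good} if $\cL\subset\cC(\e)\cap\tilde\cC(\e)$. By Lemmas \ref{lem:wpic} and \ref{lem:mp}(1), every $R\in\cL$ satisfies
\[
\rho\ge0,\qquad k\ge-\frac3n\rho-\frac2{n^2}\Scal,\qquad f\le\frac{\rho-k}{n-4}.
\]
Hence $\cL\subset\cC(\e_0)$, and \eqref{eq:k} holds for $\e_0$. Theorem \ref{thm:second} and Lemma \ref{lem:mp}(2) show that $\e_0$ is good.

Let $\e$ be good, and let $\e'<\e$ be close to $\e$. By Theorem \ref{thm:first}, \eqref{eq:compact} and compactness, $F_{\e'}(Q(R);\zeta,\eta)>0$ whenever $R\in\cL$ and $F_{\e'}(R;\zeta,\eta)\le0$. Lemma \ref{lem:mp}(2) gives $\cL\subset\cC(\e')$. Since \eqref{eq:k} holds for $\e'$, Theorem \ref{thm:second} and Lemma \ref{lem:mp}(2) show that $\e'$ is good.

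The good parameters form a closed subset of $(0,\e_0]$, so their infimum is $0$. Letting $\e\to0$ in $\tilde F_\e\ge0$ shows that $\cL$ consists of weakly PIC$_2$ tensors. Thus $R+\delta\,\Scal\,I$ is weakly PIC$_2$ wherever $t\,\Scal\ge B(n,\delta)$. Elsewhere $|R|\le C(n)B/t$. \qed

\paragraph{Derivation of Theorem \ref{thm:main1} (ancient solutions).}
Apply Theorem \ref{thm:main2} with initial time tending to $-\infty$, and then let $\delta\to0$. This gives weakly PIC$_2$.

A complete, noncompact, simply connected, weakly PIC$_2$ manifold is isometric to the product of its soul $\Sigma$ and a manifold diffeomorphic to a Euclidean space \cite[Theorem 5.1]{CRW}. A product of two factors of dimension at least two is not PIC. So in (1), $\Sigma$ is a point or has dimension $n-1$. In the latter case $\Sigma$ is simply connected and PIC$_1$, hence diffeomorphic to a sphere \cite{Br08}. Part (2) follows because complete $\kappa$-noncollapsed Type I ancient weakly PIC$_2$ flows are locally symmetric \cite{Li,LR}. \qed

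\section{Proof of Theorem \ref{thm:first}}\label{sec:first}

Fix $R$ and $(\zeta,\eta)$ as in the theorem. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute. In particular, they do not depend on $n$, $\e$ or $|\eta|$. Time plays no role in this section. Put
\[
\kappa=|\eta|^2,\quad z=\frac\eta{\sqrt\kappa},\quad K=\e\kappa\ge\e,\quad \phi=\sqrt{1+2K},\quad\psi=\phi-1,\quad s=\frac K{1+K},\quad t=1-s .
\]
With dots denoting $K\,d/dK$, we have
\begin{equation}\label{eq:phi}
Kt=s,\qquad(1+s)\dot\phi=(1+s)^2\ddot\phi=s\phi,\qquad s\le\psi\le K,\qquad \psi^2=2(K-\psi)\le Ks\phi .
\end{equation}
Also $\psi\phi\asymp K$, $s\phi\asymp\psi$ and $t\asymp\phi^{-2}$. Define
\begin{gather*}
\hat k=k+\tfrac{12}5\e^2\Scal,\quad x=A[\bar z],\quad h=\hat k+x+y=\rho+\tfrac{12}5\e^2\Scal>0,\quad Y=\frac{\phi y}{1+s},\quad c=\hat k+x+Y,\\
r=\Ric[z],\qquad\sigma=R[z\wedge\bar z],\qquad\lambda=|\Ric|,\qquad\varrho=h+|r|+\e\,\Scal .
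\end{gather*}
Then $Y\ge y$, $c\ge h$, $\dot\phi y=sY$ and $\e\lambda\lesssim\varrho\lesssim\lambda$. The equation $F_\e=0$ reads $f=\e(h+\psi y)=\e(c+sY)$.

Let $\xi_j$ be a unitary basis of $W$. On $E$, define
\begin{gather*}
L(b)=R(\zeta,\bar\zeta,\bar\zeta,b),\qquad U(q,a,b)=R(q,a,\bar\zeta,b),\qquad Z(q;a,b)=U(q,a,b)-\ip qaL(b),\\
N(q)=\sum_jZ(q;\xi_j,\bar\xi_j),\qquad m(q)=Z(q;\bar z,z)+2L(q),\qquad\alpha(q)=\Ric(q,\bar\zeta)=N(q)+m(q).
\end{gather*}
Put $\beta=L(z)$ and $A^-=A-A^T$. The Bianchi identity gives
\begin{equation}\label{eq:bianchi}
R(\zeta,\bar\zeta,a,b)=A^-(a,b),\qquad U(q,a,b)=U(q,b,a)-U(a,b,q).
\end{equation}

\subsection{The boundary calculation}

\paragraph{First variation.}
Write $p\in E$ as $p=u\eta+\sqrt\kappa\,\pi$ with $\bar\pi\in W$. Under $\eta\mapsto\eta+p$, the second term of \eqref{eq:F} changes by $2\e\re(sYu-\psi A(\bar z,\pi))+\e\Psi(p)$ up to third order, where
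\[
\begin{split}
\Psi(p)={}&y\bigl(\dot\phi(|\pi|^2-\re u^2)+2\ddot\phi(\re u)^2\bigr)-4\dot\phi\re u\,\re A(\bar z,\pi)\\
&+\psi\bigl(2\re(uA(\bar z,\pi))+x|\pi|^2-A[\bar\pi]\bigr).
\end{split}
\]
Stationarity in the directions $p\in W$, together with $A[\eta]=-f$, gives
\begin{equation}\label{eq:var1}
A(p,\bar\eta)=-\e\bigl(sYu-\psi A(\bar z,\pi)+c\ip p\eta\bigr)\qquad(p\in E).
\end{equation}
For $q\in E$, let $\Omega_q$ be the real skew map with $\Omega_q\zeta=q$ and $\Omega_qa=-\ip qa\bar\zeta-\ip{\bar q}a\zeta$ for $a\in E$. It sends $\zeta\wedge a$ to $\partial_qa:=q\wedge a-\ip qa\,\zeta\wedge\bar\zeta$. Stationarity under these rotations gives
\begin{equation}\label{eq:var2}
Z(q;\eta,\bar\eta)=-\e(\psi N+\alpha)(q)=-\e(\phi N+m)(q).
\end{equation}

\paragraph{Second variation.}
The part of $\Omega_q^2(\zeta\wedge a)$ that is invariant under $q\mapsto e^{i\theta}q$ is $\zeta\wedge(B_qa-|q|^2a)$, where $B_qa=\ip{\bar q}aq-\ip qa\bar q$. Since $F_\e=0$, the Hermitian part of the second variation in $q$ is $C=C^0+C^1$, where
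\begin{equation}\label{eq:C}
\begin{split}
C^0[q]&=R[\partial_q\eta]+\e\psi\sum_jR[\partial_q\xi_j]+\e\,\Ric[q]+\tfrac{12}5\e^3\Scal\,|q|^2,\\
C^1[q]&=\re\Bigl(A(B_q\eta,\bar\eta)+\e\psi\sum_jA(B_q\xi_j,\bar\xi_j)\Bigr).
\end{split}
\end{equation}
Put $Pb=b-\ip bz\bar z$ and $Tb=b-s\ip bz\bar z$. Thus $P$ is the Hermitian projection onto $W$; let $\bar P$ be the one onto $\bar W$. To $p\in W$ associate the conjugate variation
\[
p'=s\bar u\eta-\e T\bar p=s\bar u\eta-\e\sqrt\kappa(\bar\pi+t\bar u\bar z)\in W .
\]
Its components are $u'=s\bar u(1+\e/\kappa)$ and $\pi'=-\e\kappa^{-1/2}\bar PT\bar p$.

Vary $\eta$ within $\{\ip\eta\eta=1\}$ in the direction $p_\theta=e^{i\theta}p+e^{-i\theta}p'$. At the same time, rotate the pair by $\Omega_{e^{i\theta}q}$. Averaging the second variation over $\theta$ gives
\begin{equation}\label{eq:M}
A_*[p]+2\re D(q,\bar p)+C[q]\ge0\qquad(p\in W,\ q\in E).
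\end{equation}
Here
\begin{equation}\label{eq:Astar}
A_*[p]=A[p]+A[p']+2\e c\re\ip p{p'}+\frac\e{2\pi}\int_0^{2\pi}\Psi(p_\theta)\,d\theta
\end{equation}
and
\[
D(q,\bar p)=Z(q;\eta,\bar p)+Z(q;p',\bar\eta)+\e\dot\phi(\bar u+u')N(q)-\e\psi\bigl(Z(q;\bar\pi,z)+Z(q;\bar z,\pi')\bigr).
\]
Insert \eqref{eq:var2} into the second term. The identity $(1+s)\dot\phi=s\phi$ then cancels the leading multiple of $N(q)$. This is the purpose of the square root in \eqref{eq:F}. Define the skew form $\omega=U(\cdot,\cdot,\bar z)/\e$ and the number $\gamma=L(\bar z)/\e$. We obtain
\begin{equation}\label{eq:D}
D(q,b)=\sqrt\kappa\Bigl(Z(q;z,b)+\frac\e\kappa X(q,b)\Bigr)\qquad(b\in\bar W),
\end{equation}
where $X=X_0+X_1$ is defined on all of $E\times E$ by
\begin{align*}
X_0(q,b)&=-s\ip bz\,m(q)-K\bigl(\omega(q,Tb)-\gamma\ip q{Tb}\bigr)-\psi Z(q;Pb,z),\\
X_1(q,b)&=\frac{\e s\dot\phi}\kappa\ip bzN(q)+\e\psi Z(q;\bar z,\bar PTb).
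\end{align*}
Extend $A_*$ to $E$ by composing with $p\mapsto\tilde p=p-\ip p\eta\eta$.

\paragraph{The reaction term.}
Let $a\in E$. From now on $e_i$ is a real orthonormal basis of $E$, and $J=\sum\overline{L(e_i)}e_i$. Split the sums in \eqref{eq:Q}, for $\zeta\wedge a$, along $\mathbb C\zeta\oplus\mathbb C\bar\zeta\oplus E$. The three terms become, before the sign of the last is applied,
\begin{gather*}
|L(\bar a)|^2+|A(a,\cdot)|^2+|R(\zeta,a,\zeta,\cdot)|^2+\tfrac12|U(\cdot,\cdot,\bar a)|^2,\\
kA[a]+2\re U(J,a,\bar a)+\sum A_{ij}R(e_i,a,e_j,\bar a),\\
|L(\bar a)|^2-2\re\sum A(a,e_j)A^-(\bar a,e_j)+\{U(\cdot,a,\cdot)\}.
\end{gather*}
Therefore
\begin{gather*}
\tfrac12Q(R)[\zeta\wedge a]\ge\sum A_{ij}R(\partial_{e_i}a,\overline{\partial_{e_j}a})+2\re Z(J;a,\bar a)+|A(a,\cdot)|^2+\Gamma(a),\\
\Gamma(a):=2|L(\bar a)|^2+\tfrac12|U(\cdot,\cdot,\bar a)|^2-\{U(\cdot,a,\cdot)\}.
\end{gather*}
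For $H=\e\,\Ric+\frac{12}5\e^3\Scal\,\id$ we have $(R*H)[\zeta]=\e kh+2\e\re\alpha(J)+A\cdot H$. In the reaction of $F_\e$, the terms containing $J$ cancel by \eqref{eq:var2}. Since $\rho\le h$,
\begin{equation}\label{eq:reaction}
\frac1{2\e}F_\e(Q(R);\zeta,\eta)\ge\mathrm I+\mathrm{II}+\tfrac{12}5\e^2(\lambda^2-h\,\Scal),
\end{equation}
where
\[
\e\,\mathrm I=(A-A_*)\cdot C-A\cdot C^1+\e kh+|A(\eta,\cdot)|^2,\qquad
\e\,\mathrm{II}=A_*\cdot C+\Gamma(\eta)+\e\psi\sum_j\Gamma(\xi_j).
\]

\subsection{Size estimates}

\begin{claim}\label{cl:size}
The following bounds hold.
\begin{enumerate}
\item $\hat k,x\ge-O(\e h)$; \ $|k|+|A|+Y\lesssim h$; \ $|A(z,\cdot)|\lesssim\e h$.
\item $Y\gtr n\e\phi h$; \ $x\ge2KsY-O(\e\phi h)$; \ $\e\phi^3\lesssim1/n$.
\item $|\alpha|\lesssim\sqrt{h\lambda}$; \ $|\alpha(z)|+|\alpha(\bar z)|+|L|\lesssim\sqrt{h\varrho}$.
\item $|\Ric(z,\cdot)|\lesssim\sqrt{\varrho\lambda}$; \ $|\Ric(z,z)|\lesssim\varrho$; \ $|R[q\wedge\bar z]|\lesssim\varrho|q|^2$; \ $\sigma\ge-O(\e\varrho)$.
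\item $|\beta|^2\le\hat kx+O(\e h\varrho)$; \ $\hat k\sigma\ge x^2-O(\e h\varrho)$.
\end{enumerate}
\end{claim}

\begin{proof}
Lemma \ref{lem:link} applies. Let $S$ be the tensor in its part (3).

(1) The inequality $\tilde F_\e\ge0$ gives $\hat k\ge-3\e h$. Lemma \ref{lem:link}(1) gives $A\ge-4\e h$ and $\psi y\le3h$. Also $A\ge0$ on the hyperplane $W$, so $|A|\le\tau+8\e h$. The last bound follows from \eqref{eq:var1}.

(2) The first bound is $y\ge(n-4)f$. Apply Lemma \ref{lem:wpic}(2) to $w=\bar\eta-\kappa\eta$, which has $\ip ww=1-\kappa^2$. This gives $\kappa x=A[\bar\eta]\ge-f+2\kappa\re A(w,\bar\eta)$. For $w$ we have $u=1/\kappa-\kappa$ and $|\pi|\le1$, so \eqref{eq:var1} gives the second bound. Now $\e\phi\lesssim1/n$ by \eqref{eq:compact}. Hence $KsY\lesssim h$, and the first bound gives the third.

(3), (4) The bounds on $\Ric(z,\cdot)$ and $\Ric(z,z)$ follow from $\Ric+2\e\,\Scal\,\id\ge0$. For a real unit vector $e\in E$, use $\Ric[\zeta+\theta e-\frac12\theta^2\bar\zeta]\ge0$ for complex $|\theta|\le1$. This gives
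\[
|\alpha(e)|^2\lesssim h\,(h+|\Ric(e,e)|+\e\,\Scal),
\]
and the bounds on $\alpha$ follow.

On unit decomposable bivectors, $S-R=O(\e\lambda)$. On $\zeta\wedge z$, $\zeta\wedge\bar z$ and $z\wedge\bar z$, it is $O(\e\varrho)$. Also $\Ric(S)[z]\lesssim\varrho$. Since $S$ is weakly PIC$_2$, this gives the rest of (4). Moreover $k_S:=S[\zeta\wedge\bar\zeta]\le\hat k+3\e h$. The Cauchy--Schwarz inequality on $\zeta\wedge\mathbb C^n$ gives
\[
|L(b)+\tfrac32\e\alpha(b)|^2\le k_S\,S[\zeta\wedge\bar b].
\]
This bounds $L$. With $b=z$ it gives the first part of (5).

(5) Let $\mu>0$. Average $S[(\zeta+\theta\mu\bar z)\wedge(z+\theta\bar\zeta)]\ge0$ over $|\theta|^2=1/\mu$ to get
\[
k_S+\mu^2S[z\wedge\bar z]\ge2\mu\bigl(A^-(\bar z,z)-S[\zeta\wedge z]\bigr)=2\mu\,(x-O(\e\varrho)).
\]
Optimizing in $\mu$ gives the second part.
\end{proof}

Put $r_W=\tr_WC/\kappa\ge0$ and $C_\eta=C[\eta]-k$. By \eqref{eq:C}, \eqref{eq:var1} and Claim \ref{cl:size},
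\begin{equation}\label{eq:Crough}
C[q]=\kappa R[\partial_qz]+\e\phi\,\Ric[q]+O(\e\psi\varrho)|q|^2 .
\end{equation}
Here $\partial_zz=-\zeta\wedge\bar\zeta/\kappa$, \ $\partial_{\bar z}z=\bar z\wedge z-\zeta\wedge\bar\zeta$, and $\partial_{\xi_j}z=\xi_j\wedge z$. Hence
\begin{equation}\label{eq:Cvalues}
\begin{gathered}
C[\bar z]/\kappa=\sigma+2x+k+O(\e\phi\varrho),\qquad C(\bar z,\bar z)=x+k+O(\e\phi\varrho),\\
r_W=r-x-\sigma+\frac{\e\phi}\kappa\Scal+O(\e\varrho).
\end{gathered}
\end{equation}
In particular $\tr C\lesssim\kappa\varrho$. For $C[\eta]$ we need more precision. Up to $O(h/\kappa)$, we have $\sum_iR[\partial_ze_i]=r-3x+k$ and $R[\partial_z\bar z]=\sigma-2x+k$. By \eqref{eq:var1}, $C^1[z]=-\e sY+O(\e\psi h/\kappa)$. Thus
\begin{equation}\label{eq:Ceta}
\begin{split}
C_\eta&=K\bigl(\phi r-\psi(\sigma+x)-sY\bigr)+O(\e K\varrho)\\
&=K(\phi r_W+\sigma+x-sY)-\e^2\phi^2\Scal+O(\e K\phi\varrho).
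\end{split}
\end{equation}
Errors will be measured by
\[
\cE=\e Kh\Bigl(\phi\tilde\varrho+\sqrt{\tilde\varrho\lambda}\Bigr)+\e^2\phi^4h\lambda,\qquad\tilde\varrho=\varrho+Kr_W .
\]

\subsection{The term I}

\begin{claim}\label{cl:I}
Let $\mathcal Q=x^2+\hat k^2+Y^2+\hat kY+(2-t^2)\hat kx$ and $\sigma_+=\max\{\sigma,0\}$. Then $\tr A_*\lesssim h$, and
\[
\mathrm I\ge(K-\psi)\,r_W\tr A_*+K\mathcal Q+KsY\sigma_++\tfrac78K^2Yr_W+\e^2h\,\Scal-O(\cE).
\]
\end{claim}

\begin{proof}
For $p\in W$, put $\|p\|^2=|\pi|^2+t|u|^2$. Then $\ip p{p'}=-K\|p\|^2$. The components $(u,\pi)$ of $\e T\bar p$ are $O(\e\|p\|)$. Hence, up to $O(\e Kh)\|p\|^2$, we have
\[
A[p']/\e=K\bigl(A[\bar\pi]+2t\re(\bar uA(\bar z,\pi))+t^2x|u|^2\bigr)+s^2(c-sY)|u|^2,
\]
and the average of $\Psi$ in \eqref{eq:Astar} is
\[
sY|\pi|^2+s(1-s)Y|u|^2+\psi(x|\pi|^2-A[\bar\pi])-2s\re(\bar uA(\bar z,\pi)).
\]
The terms in $\bar uA(\bar z,\pi)$ cancel. For general $p\in E$, let $v=\ip p\eta$ and $\tilde u=u-v$. Using \eqref{eq:var1} again,
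\begin{equation}\label{eq:left}
\begin{split}
(A-A_*)[p]/\e={}&\Theta|\tilde u|^2-2sY\re(\tilde u\bar v)-(c+sY)|v|^2+2\psi\re(\bar vA(\bar z,\pi))\\
&+(2Kc-sY-\psi x)|\pi|^2-(K-\psi)A[\bar\pi]+O(\e Kh)\|\tilde p\|^2,
\end{split}
\end{equation}
where $\Theta=sx+s(2-s)\hat k+s(1+s^2)Y$. Put
\[
V=c-sY-\Theta=tx+t^2\hat k+(1-2s-s^3)Y .
\]
The trace of \eqref{eq:left} gives $\tr A_*=x+y+KV+O(\e\phi^2h)\lesssim h$.

Now pair \eqref{eq:left} with $C$. Since $C\ge0$, inequalities between Hermitian forms survive the pairing. In particular we may use $A[\bar\pi]\le y|\pi|^2$. By \eqref{eq:Cvalues}, the forms
\[
|\tilde u|^2,\qquad\re(\tilde u\bar v),\qquad|v|^2,\qquad|\pi|^2
\]
pair to $\sigma+C_\eta$, \ $x-C_\eta$, \ $k+C_\eta$, \ $r_W$ respectively, the first two up to $O(\e\phi\varrho)$. So $\|\tilde p\|^2$ pairs to $O(\phi\varrho)$.

Write $A(\bar z,\cdot)=\ip{x\bar z+a}\cdot$ with $a\in W$. The form $\bar vA(\bar z,\pi)$ pairs to $C(a,\bar z)$. By \eqref{eq:Crough} and \eqref{eq:bianchi},
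\[
C(a,\bar z)=A^-(a,z)+O\bigl(\e\phi h\sqrt{\varrho\lambda}\bigr)=|a|^2+O\bigl(\e\phi h\sqrt{\varrho\lambda}\bigr).
\]
The number $A\cdot C^1$ is given by the formula for $C^1$ with $B_q$ replaced by the map $b\mapsto\sum A^-(e_i,b)e_i$. This map sends $z$ to $xz+\bar a+O(\e h)$, which lies in $W$. By \eqref{eq:var1},
\[
A\cdot C^1/\e=-sYx+\psi\bigl(x^2+2|a|^2-\tfrac12|A^-|^2\bigr)+O(\cE)\le-sYx+\psi|a|^2+O(\cE),
\]
because $\frac12|A^-|^2\ge|A^-(\cdot,z)|^2$. Also $|A(\eta,\cdot)|^2/\e\ge Kc^2-O(\cE)$. Adding these terms and using $k\le\hat k$,
\[
\mathrm I\ge\Theta\sigma-VC_\eta-sYx-\psi y\hat k+Kc^2+\bigl(2Kc-sY-\psi x-(K-\psi)y\bigr)r_W-O(\cE).
\]
Insert \eqref{eq:Ceta}, and note that $\phi^2V=h+O(Kh)$. We obtain
\[
\begin{split}
\mathrm I-(K-\psi)r_W\tr A_*\ge{}&\bigl(s\hat k+Ks(1+s)Y\bigr)\sigma+\bigl(K(1+s)\hat k+K^2(2-s+s^2)Y-\psi^2y\bigr)r_W\\
&+Kc^2-KV(x-sY)-sYx-\psi y\hat k+\e^2h\,\Scal-O(\cE).
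\end{split}
\]
By \eqref{eq:phi}, $\psi^2y\le K^2(1-s^2)Y$. So the coefficient of $r_W$ is at least $\frac78K^2Y-O(\e Kh)$. Next use $s\hat k\sigma\ge Ktx^2-O(\cE)$ and $\psi y\le KY$. Up to $O(\cE)$, the terms quadratic in $x,\hat k,Y$ are then at least $K$ times
\[
\mathcal Q+(4s-s^2+s^3)\,xY+(s-2s^2-s^4)\,Y^2 .
\]
By Claim \ref{cl:size}(2) and $K\ge s$, the last two terms sum to at least $(s-2s^2+5s^3)Y^2-O(\e\phi h^2)$. Since $s-2s^2+5s^3\ge0$, the claim follows.
\end{proof}

\subsection{The term II}

\begin{claim}\label{cl:II}
We have $\mathrm{II}\ge-(K-\psi)\,r_W\tr A_*-K\Lambda\,\hat kx-O(\cE)$ in each of the following cases:
\begin{enumerate}
\item $K$ is below an absolute constant, and $\Lambda=2+O(K)$;
\item $K\ge K_0$ for a fixed $K_0>0$, and $\Lambda=3t$. Here the constant in $O(\cE)$ and the lower bound on $n$ may depend on $K_0$.
\end{enumerate}
\end{claim}

\begin{proof}
Put $d=U(\cdot,z,\cdot)$ and $d'=U(\cdot,\bar z,\cdot)$. Let $d_0=d(\bar z,\cdot)$, and let $d_W$ be the restriction of $d$ to $W\times E$. Put $\delta=d_0(z)$ and $w=\phi N(z)$. Skew symmetry, \eqref{eq:bianchi} and \eqref{eq:var2} give
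\begin{equation}\label{eq:rel}
\begin{gathered}
d(z,\cdot)=0,\qquad d'-d'^T=\e\omega,\qquad d'(z,\cdot)=-d_0,\qquad \sum_jd(\xi_j,\bar\xi_j)=-N(z),\\
d(\cdot,\bar z)=\e\omega(\cdot,z),\qquad\omega(q,z)=\gamma\ip qz-(\phi N+m)(q)/\kappa,\\
m(q)=-d_0(q)+2L(q)-\beta\ip q{\bar z}+\e\omega(q,z),\qquad\gamma=w+m(z)=w+\beta-\delta .
\end{gathered}
\end{equation}

\emph{Step 1: bounds.} Let $\cD=\sqrt{h\varrho}+|d|+\e|\omega|+\e|d'|$. By \eqref{eq:rel} and Claim \ref{cl:size},
\begin{gather*}
|m|+|N(z)|+|N(\bar z)|\lesssim\cD,\qquad|N|\lesssim\cD+\sqrt{h\lambda},\\
|\gamma|\lesssim\phi\cD,\qquad\gamma=\omega(\bar z,z)+O(\phi\cD/\kappa).
\end{gather*}
Inserting these bounds and \eqref{eq:rel} in the definition of $X$ gives
\begin{equation}\label{eq:X}
\begin{gathered}
|X_1|\lesssim\e\psi(\cD+|d'|),\qquad|X|\lesssim K\sqrt n\,(|\omega|+\cD),\qquad|X(\cdot,\bar z)|\lesssim s|\omega|+\psi\cD,\\
|X(z,\cdot)|\lesssim\psi\cD+\e\phi\sqrt{h\lambda},\qquad X(z,\bar z)=s(\gamma+w)+O(\e\cD).
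\end{gathered}
\end{equation}
For $b\in E$, let $\tilde b=b-\ip b{\bar\eta}\bar\eta$. By \eqref{eq:D} and \eqref{eq:var2},
\[
\kappa^{-1/2}D(q,\tilde b)-Z(q;z,b)=\frac\e\kappa X(q,b)+\e\ip b{\bar z}\bigl((\phi N+m)(q)-X(q,\bar z)\bigr).
\]
The right side has norm $O\bigl(\e|\omega|+\e\phi\cD+\e\phi\sqrt{h\lambda}\bigr)$. By \eqref{eq:M}, $|D(q,\tilde b)|^2\le C[q]\,A_*[\bar b]$. Summing over unitary bases for $q,b\in E$ bounds $|d|$. Since $\e\phi^2$ is small, we get
\[
\cD\lesssim\sqrt{h\varrho}+\e|\omega|+\e|d'| .
\]
Put $\cE'=\cE+\e K|\omega|^2+\e\psi|d'|^2$. It follows that each of
\begin{equation}\label{eq:err}
\e K\phi\cD^2,\qquad\e K\cD\sqrt{h\lambda},\qquad\e K|\omega|\cD,\qquad\e\psi|d'|\cD
\end{equation}
is $O(\cE')$. Summing instead over $q\in W$, and using $\phi^2r_W\lesssim\tilde\varrho$, gives
\begin{equation}\label{eq:CS}
(K-\psi)|d_W|^2\le(K-\psi)\,r_W\tr A_*+O(\cE').
\end{equation}

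\emph{Step 2: expansion.} Let $w_a$ be a basis of $W$ with $\ip{w_a}{w_b}=\delta_{ab}$, and put
\[
\{B,B'\}_W=\sum B(w_a,\bar w_b)\overline{B'(w_b,\bar w_a)} .
\]
Since $\sum w_a\otimes w_a=\sum e_i\otimes e_i-\eta\otimes\eta$,
\[
\{B,B'\}_W=\{B,B'\}-\kappa\bigl(B(z,\cdot),B'(\cdot,\bar z)\bigr)-\kappa\bigl(B(\cdot,\bar z),B'(z,\cdot)\bigr)+\kappa^2B(z,\bar z)\overline{B'(z,\bar z)} .
\]
Lemma \ref{lem:trace} and \eqref{eq:M} give $A_*\cdot C\ge|\{D\}_W|$. Write $\{D\}_W=\kappa\{d\}+\e\Delta$. By \eqref{eq:D}, \eqref{eq:rel}, \eqref{eq:X} and \eqref{eq:err},
\[
\begin{split}
\Delta&=2\re\{X,d\}_W+\frac\e\kappa\{X\}_W\\
&=2\re\{X_0,d\}+K\bigl(s^2|\gamma+w|^2-2s\re((\gamma+w)\bar\gamma)\bigr)+O(\cE').
\end{split}
\]
Put $\tilde d(b,q)=d(Tb,q)$. Evaluate the second slot of $X_0$ on the unitary basis $\bar z,\xi_j$. Using \eqref{eq:bianchi} and \eqref{eq:rel},
\[
\begin{split}
\{X_0,d\}={}&s|d_0|^2-2s(L,d_0)+s(\beta+\gamma)\bar\delta+K(\omega,\tilde d)\\
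&-(K\gamma+\psi\beta)\bar w/\phi+\psi\bigl(|d_W|^2-\{d\}\bigr)+O(\cE').
\end{split}
\]
By \eqref{eq:bianchi}, $\sum_i\Gamma(e_i)=2|L|^2$. Therefore
\begin{align*}
\Gamma(\eta)&=\e K\bigl(2|\gamma|^2+\tfrac12|\omega|^2\bigr)-\kappa\{d\},\\
\sum_j\Gamma(\xi_j)&=2|L|^2-2|\beta|^2-|d|^2+\{d\}+|d'|^2-\tfrac12\e^2|\omega|^2 .
\end{align*}
We complete two squares. With $\omega_*=\omega+\tilde d-\tilde d^T$,
\[
\tfrac12|\omega|^2+2\re(\omega,\tilde d)=\tfrac12|\omega_*|^2-|d_W|^2-t^2|d_0|^2+\{d\}+O(\e|\omega|\cD).
\]
With $d''$ the restriction of $d'$ to $\bar W\times\bar W$,
\[
|d'|^2=|d''|^2+2|d_0|^2-|\delta|^2+O(\e|\omega|\cD).
\]
Let $d_0^\circ$ and $L^\circ$ denote restrictions to $\bar W$. Adding up,
\begin{equation}\label{eq:II}
\begin{split}
\mathrm{II}={}&\frac1\e\bigl(A_*\cdot C-\{D\}_W\bigr)+(K-\psi)\bigl(\{d\}-|d_W|^2\bigr)+\frac K2|\omega_*|^2+\psi|d''|^2\\
&+\bigl[(s+s^2+\psi)|d_0^\circ|^2-4s\re(L^\circ,d_0^\circ)+2\psi|L^\circ|^2\bigr]+K\mathcal P+O(\cE'),
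\end{split}
\end{equation}
where
\[
\mathcal P=-t^2|\delta|^2+(1+t^2)|\gamma|^2+s^2|w|^2+2\re\Bigl(t\delta\bar w-\Bigl(\frac1\phi+st\Bigr)\gamma\bar w-\frac\psi{K\phi}\beta\bar w\Bigr).
\]
The square bracket is nonnegative because $\psi\ge s$. Next,
\[
(K-\psi)\{d\}=\frac{K-\psi}\kappa\{D\}_W+O(\cE'),\qquad 0\le\frac{K-\psi}\kappa\le\e .
\]
So this term is absorbed by the first term of \eqref{eq:II}. Since $|\omega|\le|\omega_*|+O(\cD)$ and $|d'|\le|d''|+O(\cD)$, we also have
\[
\cE'\lesssim\cE+\e K|\omega_*|^2+\e\psi|d''|^2 .
\]
Finally,
\[
\tfrac12|\omega_*|^2\ge|\omega_*(\bar z,z)|^2,\qquad\omega_*(\bar z,z)=\gamma+t\delta+O\bigl((\e+\phi/\kappa)\cD\bigr).
\]
Let $0\le\chi\le1-C_0\e$ with $\chi=O(K)$, where $C_0$ is a sufficiently large constant. Using \eqref{eq:CS}, we conclude that
\begin{equation}\label{eq:II2}
\mathrm{II}\ge-(K-\psi)\,r_W\tr A_*+K\bigl(\mathcal P+\chi|\gamma+t\delta|^2\bigr)-O(\cE).
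\end{equation}
The same estimate allows us to absorb further errors of size $\e K\cD^2$.

\emph{Step 3: the last quadratic form.} Put $v=1/\phi$ and $t_1=tv(1-v)/(1+v)$. Substituting $\delta=w+\beta-\gamma$ gives
\begin{gather*}
\mathcal P+|\gamma+t\delta|^2=\Pi+2\re\bigl(\bar\beta(t\gamma+t_1w)\bigr),\\
\Pi=\tfrac{1+v}2|\gamma-w|^2+\tfrac{1-v}2|\gamma+w|^2+|tw-s\gamma|^2 .
\end{gather*}
For small $K$ this says
\[
\mathcal P+\chi|\gamma+t\delta|^2=|\gamma-w+\beta|^2-2|\beta|^2+\chi|w+\beta|^2+O(K)\bigl(|\gamma|^2+|w|^2+|\beta|^2\bigr).
\]
Take $\chi$ to be a large absolute multiple of $K$. The right side is then at least $-(2+O(K))|\beta|^2$.

For $K\ge K_0$, write
\[
t\gamma+t_1w=(t-\tfrac12t_1)(\gamma-w)+(st+\tfrac12t_1)(\gamma+w)+t(tw-s\gamma).
\]
We have $t=2v^2/(1+v^2)\le v$, \ $0\le t_1\le\frac12st$, and $s\le\frac54(1-v)$. The Cauchy--Schwarz inequality gives
\[
|t\gamma+t_1w|^2\le t\bigl(2+\tfrac{125}{32}st\bigr)\Pi\le3t\cdot\tfrac{127}{128}\,\Pi .
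\]
Hence $\mathcal P+|\gamma+t\delta|^2\ge\frac1{128}\Pi-3t|\beta|^2$. Take $\chi=1-C_0\e$. Since $\Pi\ge(1-v)|\gamma|^2$ and $|\delta|\le\cD$, the loss $C_0\e K|\gamma+t\delta|^2$ is absorbed when $n$ is large.

In both cases, \eqref{eq:II2} and Claim \ref{cl:size}(5) complete the proof.
\end{proof}

\subsection{Conclusion}

By \eqref{eq:reaction} and Claims \ref{cl:I} and \ref{cl:II},
\begin{equation}\label{eq:final}
\begin{split}
\frac1{2\e}F_\e(Q(R);\zeta,\eta)\ge{}&K(\mathcal Q-\Lambda\hat kx)+KsY\sigma_++\tfrac78K^2Yr_W\\
&+\tfrac{12}5\e^2\lambda^2-\tfrac75\e^2h\,\Scal-O(\cE).
\end{split}
\end{equation}
Put $a=\sqrt K\,h$ and $b=\e\lambda$. Recall that $\Scal\le\sqrt n\,\lambda$.

\medskip\noindent\textbf{The case of small $K$.}
We have
\[
4(x^2+\hat k^2+Y^2+\hat kY-\hat kx)-c^2=3(x-\hat k)^2-2Y(x-\hat k)+3Y^2\ge0 .
\]
So the first term of \eqref{eq:final} is at least $(\frac14-O(K))a^2$. Since $\e\le K$ and $n\e\le\frac{11}{10}$, we have $\frac75\e^2h\,\Scal\le1.47\,ab$. Also $\cE\lesssim\sqrt K\,ab$. The form $\frac14a^2-1.47\,ab+\frac{12}5b^2$ is positive definite. Thus \eqref{eq:final} is positive when $K$ is at most an absolute constant $K_0$.

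\medskip\noindent\textbf{The case $K\ge K_0$.}
Here $2-t^2-3t\ge4s-2$, so $\mathcal Q-3t\hat kx\ge\frac12sh^2-O(\e h^2)$. By Claim \ref{cl:size}(2), the first four terms on the right of \eqref{eq:final} are at least an absolute multiple of
\[
\Sigma=a^2+b^2+n\e K\phi h\,\bigl(\sigma_++(1+K)r_W\bigr).
\]
By \eqref{eq:Cvalues} and Lemma \ref{lem:link}(2), $\tilde\varrho\lesssim h+\sqrt n\,b+\sigma_++(1+K)r_W$. Using $\e\phi^3\lesssim1/n$,
\[
\e K\phi h\tilde\varrho\lesssim n^{-1/2}\Sigma,\qquad\e Kh\lambda/\phi\lesssim\Sigma,\qquad\e^2\phi^4h\lambda+\e^2h\,\Scal\lesssim n^{-1/2}\Sigma .
\]
The term $\e Kh\sqrt{\tilde\varrho\lambda}$ is the geometric mean of the first two quantities. So the last two terms of \eqref{eq:final} are $O(n^{-1/4}\Sigma)$, and \eqref{eq:final} is positive for large $n$. This proves Theorem \ref{thm:first}.

\section{Proof of Theorem \ref{thm:second}}\label{sec:second}

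Normalize $\Scal=1$.

\subsection{Compactness}

Let $G_0=G-\e^3\id$. By Lemma \ref{lem:link}(1) and continuity,
\begin{equation}\label{eq:bdry}
R[\zeta\wedge\eta]+|\ip\eta\eta|\,G_0[\zeta]\ge0\qquad\text{whenever }\ip\zeta\zeta=\ip\zeta\eta=0 .
\end{equation}
Let $s_1\ge s_2$ be the singular values of the matrix $\mathbf X=(\eta_1,\eta_2)$. It suffices to show that, along a subsequence of any sequence of tensors and pairs with $s_1\to\infty$,
\[
R[\eta_1\wedge\eta_2]+G_0[\eta_1]+G_0[\eta_2]\ge-o(s_1^2).
\]

Suppose first that $s_2$ stays bounded. The left side is unchanged by a unitary change of $(\eta_1,\eta_2)$, and such a change keeps $|\ip{\eta_i}{\eta_j}|\le1$. So we may assume $|\eta_i|=s_i$. Then $\eta_1/s_1\to\zeta$ and $\eta_2\to\eta$, with $\ip\zeta\zeta=\ip\zeta\eta=0$ and $|\ip\eta\eta|\le1$. Now apply \eqref{eq:bdry} and $G_0[\zeta]\ge0$.

Suppose next that $s_2\to\infty$. We seek matrices $\mathbf X_\pm=\mathbf X+\bar{\mathbf X}(\mathbf X^T\bar{\mathbf X})^{-1}M_\pm$, with $M_\pm$ symmetric, such that $\mathbf X_\pm^T\mathbf X_\pm=\mathrm{diag}(1\pm1,1\mp1)$. The implicit function theorem provides them, with
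\[
\mathbf X_\pm=\mathbf X\pm\mathbf V+O(s_2^{-3}),\qquad|\mathbf V|=O(s_2^{-1}).
\]
Averaging \eqref{eq:bdry} over these two pairs gives the required bound, with error $O(s_1^2/s_2^2)$.

\subsection{The boundary calculation}

Let the minimum be $-w\le0$. Put $c=c_0+w$, $G_i=G[\eta_i]$ and $a_i=G_i+c$. Then $R[\eta_1\wedge\eta_2]=-(G_1+G_2+c)$, and Lemma \ref{lem:link}(2) gives $a_i\ge0.03\,\e^2$.

Stationarity under complex rotations of $(\eta_1,\eta_2)$ shows that $G(\eta_1,\bar\eta_2)$ is real. After a real rotation it is zero. Let $U=\{\eta_1,\eta_2\}^\perp$, and vary $\eta_i$ in directions $p_i\in U$. The first variation gives
\[
R(\eta_1,p,\bar\eta_1,\bar\eta_2)=-G(p,\bar\eta_2)\qquad(p\in U),
\]
and the same with the indices interchanged. The second variation gives
\[
R[p_1\wedge\eta_2+\eta_1\wedge p_2]+G[p_1]+G[p_2]\ge\bigl|a_2\ip{p_1}{p_1}+a_1\ip{p_2}{p_2}+2R(p_1,p_2,\bar\eta_1,\bar\eta_2)\bigr| .
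\]
Write the left side as $M_1[p_1]+2\re D(p_2,\bar p_1)+M_2[p_2]$, in a basis $u_j$ of $U$ with $\ip{u_i}{u_j}=\delta_{ij}$. Lemma \ref{lem:trace} gives $M_1\cdot M_2-\{D\}\ge(n-2)a_1a_2$.

Compute the last two sums in \eqref{eq:Q}, as well as $R*G$ and $|G|^2$, in the basis $\eta_1,\eta_2,u_j$. Use the conjugate basis in the conjugated slots. In \eqref{eq:Q} only the $u_j$ contribute. By the first variation, the terms $\sum_jG(u_j,\bar\eta_i)^2$ cancel, and we obtain
\[
\begin{split}
\tfrac12Q(R)[\eta_1\wedge\eta_2]+\sum_i(R*G)[\eta_i]&\ge M_1\cdot M_2-\{D\}-|G|^2-2G_1G_2-c(G_1+G_2)\\
&\ge(n-4)a_1a_2-|G|^2 .
\end{split}
\]
For large $n$ we have $|G|^2\le\frac{23}{10}\e^2|\Ric|^2$, and the right side is half the reaction of $c_0$. Half the reaction of $G$ is $R*G+9\e^3(|\Ric|^2\id-\Ric)$. Moreover,
\[
9\e^3\Ric[\eta_i]\le6\e^2a_i\le200\,a_1a_2 .
\]
Therefore $\frac12\tilde F_\e(Q(R);\eta_1,\eta_2)\ge(n-404)\,a_1a_2>0$. This proves Theorem \ref{thm:second}.

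\end{document}
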